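\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbP{\mathbb{P}}
\def\bbH{\mathbb{H}}
\def\bbS{\mathbb{S}}
\def\calL{\mathcal{L}}
\def\calG{\mathcal{G}}
\def\calT{\mathcal{T}}
\def\PSL{\mathrm{PSL}}

\begin{document}

\title{Dilogarithm identities for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Bridgeman's dilogarithm identity for the orthogeodesics of a hyperbolic surface to all Hitchin representations in $\PSL_d(\bbR)$. The identity is obtained by infinitely many applications of the pentagon identity. For a closed surface, we show that the entropy of the total Liouville current is constant on the Hitchin component. It follows that the self-intersection number of this current is minimal exactly at the Fuchsian representations.
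\end{abstract}

\maketitle

\section{Introduction}

Bridgeman \cite{Bridgeman11} discovered that the Rogers dilogarithm $L(u)$ ties the geometry of a hyperbolic surface to its topology. If $S$ is a compact hyperbolic surface with nonempty geodesic boundary, then
\begin{align}
\label{eq:B}
\sum_{\eta} L\biggl(\frac{1}{\cosh^2(l_\eta/2)}\biggr)=\frac{\pi^2}{2}|\chi(S)|.
\end{align}
Here $\eta$ runs over the \emph{orthogeodesics}, namely, the geodesic arcs perpendicular to $\partial S$ at both ends, and $l_\eta$ is the length of $\eta$.

This is one of three basic identities for bordered surfaces \cite{BT16}. The other two have been extended from hyperbolic structures to \emph{Hitchin representations} in $\PSL_d(\bbR)$. For the McShane--Mirzakhani identity this was done by Labourie--McShane \cite{LM09} and Huang--Sun \cite{HS23}, and for the Basmajian identity by Vlamis--Yarmola \cite{VY17}. As far as we know, the corresponding problem for \eqref{eq:B} has remained open, even for $d=3$.

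The difficulty is the following. The other two identities decompose the length of a boundary curve, and a cross ratio is enough to measure the pieces. The identity \eqref{eq:B} decomposes the \emph{volume} of the unit tangent bundle, whose total is given by the Gauss--Bonnet theorem. A Hitchin representation has a natural volume, the Liouville volume of \cite{BCLS18}, but it is not a topological invariant.

We get around this with an idea of Nakanishi \cite{Nakanishi21}. He attached $y$-variables to all walls of a cluster scattering diagram, including those that no finite sequence of mutations reaches. He then proved the resulting infinite dilogarithm identities (DIs, for short) degree by degree, by repeated use of the \emph{pentagon identity}. An argument of this kind needs no volume. We apply it to the limit curve of a Hitchin representation, where the following facts are available:
\begin{itemize}
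\item[(a).] Four points of the limit curve determine $N=d(d^2-1)/6$ positive $y$-variables.
\item[(b).] The sum $\calL$ of their dilogarithms again satisfies the pentagon identity.
\item[(c).] The sum of the numbers $\log(1+y)$ defines a measure $\omega$ on the space of geodesics, and $\calL=\frac12\omega\log(1/\omega)+O(\omega)$.
\end{itemize}
The fact (b) gives an exact identity at every finite level. The identities in \cite{Nakanishi21} hold as formal series, whereas we need numerical convergence. It comes from (c) and a doubling property of $\omega$. The result is the identity
\begin{align*}
\sum_\eta \calL(\eta)=\frac{d(d^2-1)}{12}\,\pi^2|\chi(S)|
\end{align*}
for every Hitchin representation, which is our first main result (Theorem~\ref{thm:DI}).

A closed surface $\Sigma$ has no orthogeodesics. In this case we replace the sum with an integral, and the expression $\omega\log(1/\omega)$ in (c) turns into an entropy. Our second main result (Theorem~\ref{thm:entropy}) says that the entropy of $\omega$ equals $2\pi^2N|\chi(\Sigma)|$ on the whole Hitchin component. So the quantity that satisfies a Gauss--Bonnet formula in higher rank is the entropy. As an application, we obtain a volume rigidity theorem for all $d$ (Corollary~\ref{cor:volume}).

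We end with some remarks on earlier work.

(i). With the Bloch--Wigner function in place of $L$, the sum in (b) is Goncharov's cocycle on flags \cite{Goncharov93}. It is used for 3-manifolds in \cite{GTZ15,BBI18}, and Proposition~\ref{prop:pent} is its real counterpart. Averaging a cocycle over the quotient by a lattice, as in Section~\ref{subsec:mean}, is a standard device in bounded cohomology; see \cite{BBI18}.

(ii). For $d=2$, Bridgeman \cite{Bridgeman11} derived the pentagon identity and its analogues for polygons from his volume computation. We argue in the opposite direction. A tree of orthogeodesics like the one in Section~\ref{subsec:tree} was used by Doan \cite{Doan21} for the Basmajian identity.

(iii). The summands $\omega_a$ of $\omega$ are the currents of \cite{Labourie07,MZ19}, and $\omega_1$ is the Liouville current of \cite{BCLS18}. For $d=3$, Corollary~\ref{cor:volume} is due to \cite{BCLS18}. Their proof uses a theorem of Tholozan \cite{Tholozan17} which is special to $d=3$.

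(iv). Our results apply to Hitchin representations in $\mathrm{PSp}_{2n}(\bbR)$, $\mathrm{SO}(n,n+1)$, and the split $G_2$, because these are Hitchin in some $\PSL_d(\bbR)$. We do not treat the other split groups, nor the Luo--Tan identity \cite{LT14}.

\section{Rogers dilogarithm for flags}
In this section we recall the basic notions and establish the facts (a)--(c).

\subsection{Hitchin representations}
Let $G=\PSL_2(\bbR)$, let $\Sigma=\Gamma\backslash\bbH^2$ be a closed oriented hyperbolic surface, and let $\bbS=\partial\bbH^2=\bbR\cup\{\infty\}$. Fix $d\geq2$. A representation $\rho:\Gamma\to\PSL_d(\bbR)$ is \emph{Fuchsian} if it is the composition of a discrete faithful representation in $G$ and an irreducible representation of $G$. It is \emph{Hitchin} if it can be deformed to a Fuchsian one. We fix a Hitchin representation $\rho$, and all constants below may depend on $\rho$ and $\Sigma$.

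By a \emph{divisor} we mean a finite sum $D=\sum n_jx_j$, where the points $x_j\in\bbS$ are distinct and $n_j$ are nonnegative integers. Its degree is $\sum n_j$. The divisors of degree $k$ form a compact space, the $k$th symmetric power of $\bbS$.

\begin{thm}[{Labourie \cite[Theorems 1.4 and 4.1]{Labourie06}}]
\label{thm:Frenet}
There is a continuous $\rho$-equivariant map $\xi=(\xi^0\subset\xi^1\subset\dots\subset\xi^d)$ from $\bbS$ to the space of complete flags in $\bbR^d$ with the following properties. For $D=\sum n_jx_j$ of degree $k\leq d$, let $W_D=\sum_j\xi^{n_j}(x_j)$.
\par (a). We have $\dim W_D=k$.
\par (b). If $D\to kx$, then $W_D\to\xi^k(x)$.
\end{thm}

The sum of subspaces is continuous wherever it is direct. So $W_D$ depends continuously on $D$. For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ have distinct absolute values $\lambda_1(\gamma)>\dots>\lambda_d(\gamma)$, and $\xi$ sends the attracting fixed point of $\gamma$ to the attracting flag of $\rho(\gamma)$ \cite{Labourie06}.

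\subsection{Rogers dilogarithm}
The Rogers dilogarithm is
\begin{align*}
L(u)=\sum_{j=1}^\infty\frac{u^j}{j^2}+\frac12\log u\log(1-u)\quad(0<u<1).
\end{align*}
It increases from $0$ to $\pi^2/6$. We use the cross ratio
\begin{align*}
[x_1,x_2,x_3,x_4]=\frac{(x_1-x_2)(x_3-x_4)}{(x_1-x_3)(x_2-x_4)}.
\end{align*}
It lies in $(0,1)$ if and only if the four points are in cyclic order for one of the two orientations of the projective line. A cyclic shift of the points changes $u$ to $1-u$. We have \cite{Lewin81}
\begin{gather}
\label{eq:Euler}
L(u)+L(1-u)=\frac{\pi^2}{6},\\
\label{eq:Abel}
\sum_{j\in\mathbb{Z}/5}L([x_{j+1},x_{j+2},x_{j+3},x_{j+4}])=\frac{\pi^2}{3},
\end{gather}
where $x_1,\dots,x_5$ are in cyclic order. The second one is the \emph{pentagon identity}.

\subsection{$y$-variables and pentagon identity}
For a divisor $D$ of degree $d-2$, consider the continuous map
\begin{align*}
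\pi_D:\bbS\to\bbP(\bbR^d/W_D),\quad x\mapsto W_{D+x}/W_D.
\end{align*}
It is injective, because $W_{D+x}+W_{D+x'}=W_{D+x+x'}=\bbR^d$ for $x\neq x'$. Thus it is a homeomorphism of circles. Therefore, for $x_1,\dots,x_4\in\bbS$ in positive cyclic order, we have
\begin{align*}
u_D=u_D(x_1,x_2,x_3,x_4):=[\pi_D(x_1),\pi_D(x_2),\pi_D(x_3),\pi_D(x_4)]\in(0,1).
\end{align*}
We set
\begin{align*}
N=\binom{d+1}{3}=\frac{d(d^2-1)}{6},\qquad \kappa=\frac{N\pi^2}{6}.
\end{align*}

\begin{defn}[Dilogarithm of a box]
For $x_1,\dots,x_4$ in positive cyclic order, let
\begin{align}
\label{eq:calL}
\calL(x_1,x_2,x_3,x_4):=\sum_D L(u_D),
\end{align}
where $D$ runs over the $N$ divisors of degree $d-2$ supported in $\{x_1,\dots,x_4\}$. The product $Q=I\times J$ of the disjoint intervals $I=[x_1,x_2]$ and $J=[x_3,x_4]$ is called a \emph{box}. We also write \eqref{eq:calL} as $\calL(I,J)$ or $\calL(Q)$.
\end{defn}

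Fix a Euclidean structure on $\bbR^d$. For $D=\sum n_jx_j$ of degree at most $d$, let $\Delta(D)\in(0,1]$ be the norm of the wedge product of unit generators of the lines $\bigwedge^{n_j}\xi^{n_j}(x_j)$. Using orthonormal bases adapted to the flags, we obtain
\begin{align}
\label{eq:u}
u_D&=\frac{\Delta(D+x_1+x_2)\,\Delta(D+x_3+x_4)}{\Delta(D+x_1+x_3)\,\Delta(D+x_2+x_4)},\\
\label{eq:1-u}
1-u_D&=\frac{\Delta(D+x_2+x_3)\,\Delta(D+x_1+x_4)}{\Delta(D+x_1+x_3)\,\Delta(D+x_2+x_4)}.
\end{align}

\begin{rem}
The sum of \eqref{eq:u} and \eqref{eq:1-u} is the exchange relation for one of the $N$ mutations that realize a flip in \cite[\S10]{FG06}. The ratio $y_D=u_D/(1-u_D)$ of its two monomials is the $y$-variable of this mutation. In the notation of \cite{Nakanishi21}, $\calL=\sum_D\tilde L(y_D)$.
\end{rem}

\begin{prop}
\label{prop:pent}
The function $\calL$ is continuous and $\Gamma$-invariant, and it satisfies the following identities for points in positive cyclic order:
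\begin{gather}
\label{eq:refl}
\calL(x_1,x_2,x_3,x_4)+\calL(x_2,x_3,x_4,x_1)=\kappa,\\
\label{eq:pent}
\sum_{j\in\mathbb{Z}/5}\calL(x_{j+1},x_{j+2},x_{j+3},x_{j+4})=2\kappa.
\end{gather}
In particular, $\calL(I,J)=\calL(J,I)$.
\end{prop}
\begin{proof}
The continuity and the invariance are clear, and \eqref{eq:refl} follows from \eqref{eq:Euler}. Let us prove \eqref{eq:pent}. All divisors in this proof are supported in $\{x_1,\dots,x_5\}$. For $D$ of degree $d-2$, put $L_j(D)=L(u_D(x_{j+1},\dots,x_{j+4}))$. Applying \eqref{eq:Abel} to the points $\pi_D(x_j)$, we have
\begin{align}
\label{eq:P1}
\sum_jL_j(D)=\pi^2/3.
\end{align}

Next, let $E$ be of degree $d-3$, and let $p_j=W_{E+x_j}/W_E$. These are five points in the projective plane $\bbP(\bbR^d/W_E)$. By Theorem~\ref{thm:Frenet} (a), no three of them are collinear, so they lie on a smooth conic. For $i\neq j$, the point $\pi_{E+x_j}(x_i)$ is the projection of $p_i$ from $p_j$. This projection identifies the conic with a projective line. Hence $u_{E+x_j}(x_{j+1},\dots,x_{j+4})$ is the cross ratio of $p_{j+1},\dots,p_{j+4}$ on the conic. These five cross ratios are in $(0,1)$, so $p_1,\dots,p_5$ are in cyclic order on the conic. By \eqref{eq:Abel} again,
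\begin{align}
\label{eq:P2}
\sum_jL_j(E+x_j)=\pi^2/3.
\end{align}

Add \eqref{eq:P1} over all $D$ and subtract \eqref{eq:P2} over all $E$. The surviving terms are the $L_j(D)$ such that $x_j$ does not occur in $D$, and they form the LHS of \eqref{eq:pent}. The RHS follows from $\binom{d+2}{4}-\binom{d+1}{4}=N$.
\end{proof}

We use the pentagon identity through the following two consequences.

\begin{lem}
\label{lem:subdiv}
(a). Let $I\times J$ be a box. Subdivide $I$ and $J$ into finitely many intervals $I_i$ and $J_j$, respectively. Then
\begin{align}
\label{eq:subdiv}
\sum_{i,j}\calL(I_i,J_j)-\sum_i\calL(I_i,J)-\sum_j\calL(I,J_j)+\calL(I,J)=0.
\end{align}
\par (b). Subdivide $\bbS$ into six intervals. The sum of $\calL(I,J)$ over the nine unordered pairs of disjoint ones is $3\kappa$.
\end{lem}
\begin{proof}
Put $F(x)=\calL(x_1,x_2,x_3,x)$ and $J=[x_4,x_5]$. By \eqref{eq:refl}, the identity \eqref{eq:pent} can be written as
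\begin{align}
\label{eq:add}
\calL([x_1,x_2],J)+\calL([x_2,x_3],J)-\calL([x_1,x_3],J)=F(x_5)-F(x_4).
\end{align}

(a). By repeated use of \eqref{eq:add}, the function $J\mapsto\sum_i\calL(I_i,J)-\calL(I,J)$ is additive under subdivision of $J$. This is \eqref{eq:subdiv}.

(b). Let $x_1,\dots,x_6$ be the end points. If we remove $x_2$, the corresponding sum for five intervals is $2\kappa$ by \eqref{eq:pent}. We apply \eqref{eq:add} to $[x_4,x_5]$ and $[x_5,x_6]$. Then the difference of the two sums is
\begin{align*}
F(x_6)-F(x_4)+\calL(x_1,x_2,x_3,x_4)+\calL(x_2,x_3,x_6,x_1),
\end{align*}
which is $\kappa$ by \eqref{eq:refl}.
\end{proof}

\subsection{Total Liouville current}
Let $\calG=\{(x,x')\in\bbS^2\mid x\neq x'\}$ be the space of oriented geodesics. For $1\leq a\leq d-1$ and a box $Q=[x_1,x_2]\times[x_3,x_4]$, let
\begin{align*}
\omega_a(Q):=-\sum_D\log(1-u_D)=\sum_D\log(1+y_D)>0,
\end{align*}
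where $D=\sum_{j=1}^4n_jx_j$ runs over the divisors of degree $d-2$ with $n_1+n_2=a-1$.

\begin{lem}
Let $K_a(x,x')=\Delta(ax+(d-a)x')$. Then
\begin{align}
\label{eq:omega}
\omega_a(Q)=\log\frac{K_a(x_1,x_3)K_a(x_2,x_4)}{K_a(x_2,x_3)K_a(x_1,x_4)}.
\end{align}
\end{lem}
\begin{proof}
Put $\Delta_{r,s}=\Delta(rx_1+(a-r)x_2+sx_3+(d-a-s)x_4)$. If $n_1=r$ and $n_3=s$, then \eqref{eq:1-u} reads
\begin{align*}
1-u_D=\frac{\Delta_{r,s+1}\Delta_{r+1,s}}{\Delta_{r+1,s+1}\Delta_{r,s}}.
\end{align*}
The product over $0\leq r<a$ and $0\leq s<d-a$ telescopes, and we obtain \eqref{eq:omega}.
\end{proof}

Thus $\omega_a$ is a positive, additive, and continuous function of boxes. So it extends to a $\Gamma$-invariant Radon measure on $\calG$ for which the boundary of every box is null. The flip $(x,x')\mapsto(x',x)$ exchanges $\omega_a$ and $\omega_{d-a}$.

\begin{defn}[Total Liouville current]
We call $\omega=\omega_1+\dots+\omega_{d-1}$ the \emph{total Liouville current} of $\rho$. It is invariant under the flip.
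\end{defn}

\begin{lem}
\label{lem:asym}
There is a constant $C$ such that every box $Q$ with $\omega(Q)\leq1$ satisfies
\begin{align*}
\Bigl|\calL(Q)-\frac12\,\omega(Q)\log\frac{1}{\omega(Q)}\Bigr|\leq C\omega(Q).
\end{align*}
\end{lem}
\begin{proof}
Put $t_D=-\log(1-u_D)$ and $t=\sum_Dt_D=\omega(Q)$. By the definition of $L$, we have $L(u_D)=\frac12t_D\log(1/t_D)+O(t_D)$. Moreover, $\sum_Dt_D\log(1/t_D)-t\log(1/t)$ is $t$ times the entropy of the probability vector $(t_D/t)_D$. So it lies between $0$ and $t\log N$.
\end{proof}

Fix a round metric on $\bbS$. We write $X\asymp Y$ if $X/Y$ is bounded above and below by positive constants.

\begin{lem}[Doubling property]
\label{lem:doubling}
Let $\varepsilon>0$. Let $I$, $I'$, $J$ be intervals such that $I$ and $I'$ have length at least $\varepsilon$ and distance at least $\varepsilon$ from $J$. Then $\omega(I\times J)\asymp\omega(I'\times J)$, where the constants depend on $\varepsilon$ but not on the intervals.
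\end{lem}
\begin{proof}
Let $D'$ and $D''$ be divisors with disjoint supports and total degree at most $d$. Then
\begin{align*}
\Delta(D'+D'')=\Delta(D')\,\Delta(D'')\,\delta(D',D''),
\end{align*}
where $\delta(D',D'')$ is the norm of the wedge product of unit generators of the top exterior powers of $W_{D'}$ and $W_{D''}$. By Theorem~\ref{thm:Frenet}, $\delta$ is positive and continuous. Hence $\delta\asymp1$ on the compact set of pairs whose supports have distance at least $\varepsilon$.

Let $I=[x_1,x_2]$ and $J=[x_3,x_4]$. The distance between $x_1$ and $x_2$ is at least $\varepsilon$. Therefore $\Delta(D'+D'')\asymp\Delta(D'')$ whenever $D'$ is supported in $\{x_1,x_2\}$ and $D''$ is supported in $\{x_3,x_4\}$. Write a divisor $D$ in \eqref{eq:calL} as $D'+D''$ in this way. By \eqref{eq:1-u} we have $1-u_D\asymp1$. Then, by \eqref{eq:u},
\begin{align*}
-\log(1-u_D)\asymp u_D\asymp\frac{\Delta(D'')\,\Delta(D''+x_3+x_4)}{\Delta(D''+x_3)\,\Delta(D''+x_4)}.
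\end{align*}
The last expression does not involve $I$. Summing over $D$, we obtain the claim.
\end{proof}

\section{Dilogarithm identities for surfaces with boundary}

\subsection{Dilogarithm of an orthogeodesic}
Let $S$ be a compact connected oriented hyperbolic surface with nonempty geodesic boundary. A representation of $\pi_1(S)$ in $\PSL_d(\bbR)$ is \emph{Hitchin} if it can be deformed to a Fuchsian one through representations whose boundary holonomies are purely loxodromic \cite{LM09}. By \cite[\S9.2]{LM09}, it is the restriction of a Hitchin representation of the double $\Sigma$ of $S$. So the results of the previous section apply.

The universal cover $\tilde S$ is a convex subset of $\bbH^2$ bounded by geodesics, which we call the \emph{boundary lines}. Each boundary line cuts off a closed interval of $\bbS$ on the side away from $\tilde S$. We call it the \emph{gap} of the line. Distinct gaps are disjoint. The oriented orthogeodesics of $S$ correspond to the $\pi_1(S)$-orbits of ordered pairs of distinct boundary lines.

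\begin{defn}[Dilogarithm of an orthogeodesic]
For an orthogeodesic $\eta$, let $\calL(\eta):=\calL(B,B')$, where $B$ and $B'$ are the gaps of the boundary lines joined by a lift of $\eta$.
\end{defn}

The four flags used here are the attracting and repelling flags of the holonomies of the two boundary lines. So $\calL(\eta)$ depends only on the representation of $\pi_1(S)$. Now we state the first main theorem.

\begin{thm}
\label{thm:DI}
For every Hitchin representation of $\pi_1(S)$ in $\PSL_d(\bbR)$, we have
\begin{align}
\label{eq:DI}
\sum_\eta\calL(\eta)=\frac{d(d^2-1)}{12}\,\pi^2|\chi(S)|,
\end{align}
where the sum is over all unoriented orthogeodesics of $S$.
\end{thm}

The proof has two steps. We first construct a finite identity at each level $n$ by the pentagon identity. Then we show that its remainder term tends to zero.

\subsection{Tree of hexagons}
\label{subsec:tree}
Write $\chi=\chi(S)$. Cut $S$ into $2|\chi|$ right-angled hexagons along $3|\chi|$ disjoint simple orthogeodesics. We call their lifts to $\tilde S$ the \emph{seams}. The dual graph of the lifted decomposition is a trivalent tree $\calT$. The group $\pi_1(S)$ acts freely on $\calT$, with $2|\chi|$ orbits of vertices and $6|\chi|$ orbits of oriented edges.

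Let $e$ be an oriented edge of $\calT$, and let $\bar e$ be its reverse. The seam dual to $e$ joins two boundary lines, and the complement of their gaps consists of two arcs. Let $I(e)$ be the closure of the arc ahead of $e$. Then $I(\bar e)$ is the closure of the other arc. The hexagon at the head of $e$ meets a third boundary line, whose gap we denote by $B(e)$. If $e'$ and $e''$ are the two edges that follow $e$, we have a subdivision
\begin{align}
\label{eq:split}
I(e)=I(e')\cup B(e)\cup I(e'').
\end{align}

For a path $p=(e_1,\dots,e_n)$ in $\calT$ without backtracking, let
\begin{align*}
I_p^-=I(\bar e_1),\quad I_p^+=I(e_n),\quad B_p^-=B(\bar e_1),\quad B_p^+=B(e_n).
\end{align*}
Since $I_p^-\subset I(\bar e_n)$, the product $I_p^-\times I_p^+$ is a box. Let $P_n$ be a set of representatives of the orbits of such paths of length $n\geq1$. It has $6|\chi|\,2^{n-1}$ elements. We define
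\begin{align*}
a_n=\sum_{p\in P_n}\calL(I_p^-,I_p^+),\quad
b_n=\sum_{p\in P_n}\calL(B_p^-,I_p^+),\quad
c_n=\sum_{p\in P_n}\calL(B_p^-,B_p^+).
\end{align*}
Reversing the paths, we also have $b_n=\sum_{p\in P_n}\calL(I_p^-,B_p^+)$. Finally, let $c_0$ be the sum of $\calL(\eta)$ over the $6|\chi|$ oriented orthogeodesics along which we cut $S$.

\begin{lem}
\label{lem:count}
We have $\sum_{n\geq0}c_n=2\sum_\eta\calL(\eta)$.
\end{lem}
\begin{proof}
The hexagons that meet a given boundary line form a bi-infinite path in $\calT$. Take an ordered pair of distinct boundary lines. If their paths have a common vertex, then the two lines are joined by a unique seam. Otherwise, there is a unique shortest path $p$ from the first path to the second, and the two gaps are $B_p^-$ and $B_p^+$. Every path $p$ of positive length arises exactly once in this way. So $\sum c_n$ counts every oriented orthogeodesic once.
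\end{proof}

\subsection{Construction of DI by pentagon identity}
The following finite identity plays the role of the reduction at a fixed degree in \cite{Nakanishi21}.

\begin{prop}
\label{prop:level}
Let $r_n=a_{n+1}-a_n+2b_n$. For every $n\geq1$, we have
\begin{align}
\label{eq:level}
c_0+c_1+\dots+c_{n-1}+r_n=6\kappa|\chi|.
\end{align}
\end{prop}
\begin{proof}
For an oriented edge $e$, the intervals $I(e)$, $I(\bar e)$ and the two gaps at the ends of its seam subdivide $\bbS$ into four parts. Summing \eqref{eq:refl} over $P_1$, we have
\begin{align}
\label{eq:edge}
a_1+c_0=6\kappa|\chi|.
\end{align}

For a vertex with outgoing edges $e_1$, $e_2$, $e_3$, the intervals $I(e_i)$ and $B(\bar e_i)$ subdivide $\bbS$ into six parts. The disjoint pairs among them are
\begin{align*}
\{I(e_i),I(e_j)\},\quad\{B(\bar e_i),I(e_i)\},\quad\{B(\bar e_i),B(\bar e_j)\}\qquad(i\neq j).
\end{align*}
By Lemma~\ref{lem:subdiv} (b), the sum of $\calL$ over the \emph{ordered} disjoint pairs is $6\kappa$. Let us add this over the orbits of vertices. The pairs of the first type give $a_2$, and those of the second type give $2b_1$. Those of the third type give $2c_0$, because each seam lies in two hexagons. Thus
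\begin{align}
\label{eq:vertex}
a_2+2b_1+2c_0=12\kappa|\chi|.
\end{align}
Subtracting \eqref{eq:edge} from \eqref{eq:vertex}, we obtain \eqref{eq:level} for $n=1$.

For $p\in P_n$, subdivide both $I_p^-$ and $I_p^+$ into three parts by \eqref{eq:split}, and apply \eqref{eq:subdiv}. A part other than a gap corresponds to an extension of $p$ by one edge. So the sum over $P_n$ gives
\begin{align*}
(a_{n+2}+2b_{n+1}+c_n)-2(a_{n+1}+b_n)+a_n=0.
\end{align*}
This says that $r_n=c_n+r_{n+1}$, and \eqref{eq:level} follows by induction.
\end{proof}

\begin{lem}
\label{lem:remainder}
The sequences $a_n$ and $b_n$ tend to zero exponentially fast.
\end{lem}
\begin{proof}
There are only finitely many orbits of oriented edges, and $I(e)$ is disjoint from $I(\bar e)$. By Lemma~\ref{lem:doubling} and the invariance of $\omega$, there is $\theta\in(0,1)$ such that
\begin{align*}
\omega(J\times B(e))\geq\theta\,\omega(J\times I(e))
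\end{align*}
for every $e$ and every interval $J\subset I(\bar e)$. Put $w_n=\sum_{p\in P_n}\omega(I_p^-\times I_p^+)$. Taking $e=e_n$ and $J=I_p^-$, and using \eqref{eq:split}, we obtain $w_{n+1}\leq(1-\theta)w_n$.

For $t>0$ we have $t\log(1/t)\leq nt+e^{-n}$. Also, $\calL\leq\kappa$. So, by Lemma~\ref{lem:asym}, there is a constant $C$ such that
\begin{align*}
\calL(Q)\leq C\bigl(n\,\omega(Q)+e^{-n}\bigr)
\end{align*}
for every box $Q$ and every $n\geq1$. Since $B_p^-\subset I_p^-$, both $a_n$ and $b_n$ are at most $C(nw_n+3|\chi|(2/e)^n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DI}]
Let $n\to\infty$ in \eqref{eq:level}. By Lemmas~\ref{lem:count} and \ref{lem:remainder}, we obtain $\sum_\eta\calL(\eta)=3\kappa|\chi|$, which is \eqref{eq:DI}.
\end{proof}

\section{Dilogarithm identities and entropy for closed surfaces}

\subsection{Integral form of DI}
\label{subsec:mean}
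We return to the closed surface $\Sigma$. Identify its unit tangent bundle with $\Gamma\backslash G$, so that the geodesic flow is the right multiplication by $\phi_t:z\mapsto e^tz$. The map $g\mapsto(g0,g\infty)$ identifies $G/\{\phi_t\}$ with $\calG$. A $\Gamma$-invariant Radon measure $\mu$ on $\calG$ gives a finite flow-invariant measure $m_\mu=\mu\otimes dt$ on $\Gamma\backslash G$.

The hyperbolic Liouville current $\omega_0=dx\,dx'/(x-x')^2$ satisfies
\begin{align*}
\omega_0([x_1,x_2]\times[x_3,x_4])=-\log(1-[x_1,x_2,x_3,x_4]).
\end{align*}
The measure $dg:=m_{\omega_0}$ is a Haar measure. It is half of the usual volume of the unit tangent bundle \cite{Bridgeman11}, so its total mass is
\begin{align*}
V=2\pi^2|\chi(\Sigma)|.
\end{align*}

\begin{prop}
\label{prop:mean}
For $x_1,\dots,x_4$ in positive cyclic order, we have
\begin{align}
\label{eq:mean}
\int_{\Gamma\backslash G}\calL(gx_1,gx_2,gx_3,gx_4)\,dg=NV\,L([x_1,x_2,x_3,x_4]).
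\end{align}
\end{prop}
\begin{proof}
The LHS is a $G$-invariant function of the four points. So it equals $f([x_1,\dots,x_4])$ for a bounded continuous function $f$ on $(0,1)$. If $x_2\to x_1$, the integrand tends to zero by \eqref{eq:omega} and Lemma~\ref{lem:asym}. Hence $f(0+)=0$, and then $f(1-)=\kappa V$ by \eqref{eq:refl}. By \eqref{eq:pent},
\begin{align}
\label{eq:fpent}
\sum_{j\in\mathbb{Z}/5}f([x_{j+1},x_{j+2},x_{j+3},x_{j+4}])=2\kappa V.
\end{align}

The rest is the classical characterization of $L$ by the pentagon identity, and we include the argument. Take $x_1<\dots<x_5$ in $\bbR$, and integrate \eqref{eq:fpent} against a smooth bump function of $x_5$. In each of the four terms that involve $x_5$, use the cross ratio as the variable of integration. This shows that these four integrals are smooth in $x_1,\dots,x_4$. Hence $f$ is smooth. Each of these four terms omits one of $x_1,\dots,x_4$. So \eqref{eq:fpent} implies
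\begin{align*}
\partial_{x_1}\partial_{x_2}\partial_{x_3}\partial_{x_4}f([x_1,x_2,x_3,x_4])=0.
\end{align*}
Expand this by the chain rule, fix $x_1$, $x_3$, $x_4$, and let $x_2$ run over $(x_1,x_3)$. We obtain a linear ordinary differential equation of order four on $(0,1)$, whose leading coefficient $\prod_j\partial_{x_j}[x_1,\dots,x_4]$ does not vanish. The linearly independent functions $1$, $\log u$, $\log(1-u)$, and $L(u)$ satisfy it, the last one by \eqref{eq:Abel}. So $f$ is a linear combination of them. By the limits at $0$ and $1$, we have $f=NVL$.
\end{proof}

\subsection{Entropy of total Liouville current}

\begin{defn}[Entropy of a current]
Let $\mu\neq0$ be a $\Gamma$-invariant Radon measure on $\calG$, and let $|m_\mu|$ be the total mass of $m_\mu$. The \emph{entropy} $h(\mu)$ is $|m_\mu|$ times the Kolmogorov--Sinai entropy of the time-one map of the geodesic flow with respect to $m_\mu/|m_\mu|$.
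\end{defn}

By Abramov's formula, $h(\mu)$ does not depend on the hyperbolic metric of $\Sigma$. The following is the second main theorem.

\begin{thm}
\label{thm:entropy}
For every Hitchin representation of $\pi_1(\Sigma)$ in $\PSL_d(\bbR)$, the total Liouville current satisfies
\begin{align*}
h(\omega)=NV=\frac{d(d^2-1)}{3}\,\pi^2|\chi(\Sigma)|.
\end{align*}
\end{thm}

We deduce it from \eqref{eq:mean} for the thin boxes
\begin{align*}
Q_T=[-1,1]\times\{x\in\bbS\mid |x|\geq e^T\}\qquad(T\to\infty).
\end{align*}
Let $M\geq1$. We say that $I\times J$ is an \emph{$(M,T)$-box} if the following hold:
\begin{itemize}
\item $I\subset\bbR$ contains $0$, and its Euclidean length is between $M^{-1}$ and $M$.
\item $J$ contains $\infty$, and the Euclidean length of $\{1/x\mid x\in J\}$ is between $M^{-1}e^{-T}$ and $Me^{-T}$.
\end{itemize}
For $\sigma=(p,q)\in\calG$ with $|p|<|q|$, define $s_\sigma\in G$ by
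\begin{align*}
s_\sigma^{-1}(z)=\frac{z-p}{1-z/q}.
\end{align*}
Then $s_\sigma$ sends $(0,\infty)$ to $\sigma$. If $T\geq2$ and $\sigma\in Q_T$, then $s_\sigma^{-1}Q_T$ is a $(10,T)$-box.

\begin{lem}
\label{lem:local}
Let $\psi_T(g)=-\log\omega(gQ_T)$, which is a continuous function on $\Gamma\backslash G$.
\par (a). Fix $M$. For all large $T$, all $(M,T)$-boxes $Q$, and all $g\in G$, we have $\omega(gQ)\asymp\omega(gQ_T)$, where the constants do not depend on $T$, $Q$, and $g$.
\par (b). As $T\to\infty$ through the integers, we have
\begin{align*}
\frac1T\int_{\Gamma\backslash G}\psi_T\,dm_\omega\to h(\omega).
\end{align*}
\end{lem}
\begin{proof}
(a). Let $Q=I\times J$. By the $\Gamma$-invariance of $\omega$, we may assume that $g$ is in a fixed compact set. Then Lemma~\ref{lem:doubling} gives $\omega(gI\times gJ)\asymp\omega(g[-1,1]\times gJ)$. For the next comparison we assume instead that $g\phi_T$ is in this compact set. The intervals $\phi_{-T}J$ and $\{|x|\geq1\}$ have lengths bounded below in the round metric, and so are their distances from $\phi_{-T}[-1,1]$. Therefore Lemma~\ref{lem:doubling} and the flip invariance give $\omega(g[-1,1]\times gJ)\asymp\omega(gQ_T)$.

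(b). Let $U$ be a small $\varepsilon$-ball around the identity for a left-invariant metric on $G$. The Bowen ball $\mathcal{B}_T(g,\varepsilon)$ of the time-one map is the injective image of $gU_T$, where
\begin{align*}
U_T=\{k\in G\mid\phi_{-t}k\phi_t\in U\ (t=0,1,\dots,T)\}.
\end{align*}
The set $U_T$ lies between two sets of the form $\{s_\sigma\phi_t\mid\sigma\in Q,\ |t|\leq c\}$, where $Q$ is an $(M,T)$-box, and $M$ and $c>0$ depend only on $\varepsilon$. Thus, by (a),
\begin{align*}
-\log m_\omega(\mathcal{B}_T(g,\varepsilon))=\psi_T(g)+O(1)
\end{align*}
for each small $\varepsilon$.

The measure $m_\omega$ has no atoms and has finite entropy. So the theorem of Brin--Katok \cite{BK83} applies. It says that the upper and lower limits of $-T^{-1}\log m_\omega(\mathcal{B}_T(g,\varepsilon))$ have a common limit as $\varepsilon\to0$ for almost every $g$, and that the $m_\omega$-integral of this limit is $h(\omega)$. Hence $\psi_T/T$ converges almost everywhere to a function with integral $h(\omega)$. Applying (a) to $Q=Q_{T+1}$, we see that $\psi_{T+1}-\psi_T$ is uniformly bounded. So $\psi_T/T$ is uniformly bounded, and the claim follows by dominated convergence.
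\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
For every bounded Borel function $\psi$ on $\Gamma\backslash G$, we have
\begin{align}
\label{eq:unfold}
\int_{\Gamma\backslash G}\psi(g)\,\omega(gQ_T)\,dg
=\int_{Q_T}\int_{\Gamma\backslash G}\psi(vs_\sigma^{-1})\,dm_\omega(v)\,d\omega_0(\sigma).
\end{align}
To see this, we use a fundamental domain and replace $\Gamma\backslash G$ with $G$, and $\psi$ with a compactly supported function. Then the LHS is
\begin{align*}
\int_\calG\int_G\psi(g)\,1_{Q_T}(g^{-1}\sigma')\,dg\,d\omega(\sigma').
\end{align*}
For a fixed $\sigma'$, choose $v'\in G$ over $\sigma'$ and substitute $g=v'k^{-1}$. The condition $g^{-1}\sigma'\in Q_T$ means that $k=s_\sigma\phi_t$ with $\sigma\in Q_T$. Since $G$ is unimodular, $dg=dk=d\omega_0(\sigma)\,dt$. Putting $v=v'\phi_{-t}$, we obtain \eqref{eq:unfold}.

Let $w_T=\omega_0(Q_T)$. By \eqref{eq:unfold} with $\psi=1$, we have $\int\omega(gQ_T)\,dg=|m_\omega|\,w_T$. By Lemma~\ref{lem:local} (a), we have $\psi_T(vs_\sigma^{-1})=\psi_T(v)+O(1)$ uniformly for $\sigma\in Q_T$. So \eqref{eq:unfold} with $\psi=\psi_T$ and Lemma~\ref{lem:local} (b) give
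\begin{align*}
\int_{\Gamma\backslash G}\psi_T(g)\,\omega(gQ_T)\,dg=w_T\bigl(T\,h(\omega)+o(T)\bigr).
\end{align*}
The continuous functions $\omega(gQ_T)$ on $\Gamma\backslash G$ decrease to zero, so they converge uniformly. Therefore, by Lemma~\ref{lem:asym},
\begin{align}
\label{eq:side1}
\int_{\Gamma\backslash G}\calL(gQ_T)\,dg=\frac12w_T\bigl(T\,h(\omega)+o(T)\bigr).
\end{align}

On the other hand, the cross ratio of the corners of $Q_T$ is $\cosh^{-2}(T/2)$, which is asymptotic to $w_T$. By Proposition~\ref{prop:mean}, the LHS of \eqref{eq:side1} equals
\begin{align*}
NV\,L(\cosh^{-2}(T/2))=\frac12w_T\bigl(T\,NV+o(T)\bigr).
\end{align*}
Comparing the two expressions, we obtain $h(\omega)=NV$.
\end{proof}

\subsection{Volume rigidity}
A flip-invariant, $\Gamma$-invariant Radon measure on $\calG$ is a geodesic current in the sense of Bonahon \cite{Bonahon88}. Let $i(\cdot,\cdot)$ be the intersection form of geodesic currents. With our normalization, $i(\omega_0,\gamma)$ is the hyperbolic length of $\gamma$, and $i(\omega_0,\omega_0)=\pi^2|\chi(\Sigma)|$. Following \cite{BCLS18}, we regard $i(\omega,\omega)$ as a volume of $\rho$.

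\begin{cor}
\label{cor:volume}
For every Hitchin representation $\rho$ of $\pi_1(\Sigma)$ in $\PSL_d(\bbR)$, we have
\begin{align*}
i(\omega,\omega)\geq N^2\pi^2|\chi(\Sigma)|.
\end{align*}
The equality holds if and only if $\rho$ is Fuchsian.
\end{cor}

We use the following results of Potrie--Sambarino \cite[Theorem B and \S1]{PS17}.
\begin{itemize}
\item[(i)] For $1\leq b\leq d-1$, there is a positive H\"older function $f_b$ on $\Gamma\backslash G$ whose integral along each closed geodesic $\gamma$ is $\ell_b(\gamma)=\log(\lambda_b(\gamma)/\lambda_{b+1}(\gamma))$. The exponential growth rate of the closed geodesics counted by $\ell_b$ is $1$. Equivalently, the pressure of $-f_b$ is zero.
\item[(ii)] The growth rate for $\log(\lambda_1/\lambda_d)$ is at most $1/(d-1)$, with equality only if $\rho$ is Fuchsian.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
For $\gamma\neq1$, let $I$ be one of the two intervals bounded by its fixed points, and let $J$ be a fundamental interval for $\gamma$ in the other one. Then $i(\omega,\gamma)=\omega(I\times J)$. By \eqref{eq:omega},
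\begin{align*}
i(\omega,\gamma)=\sum_{a=1}^{d-1}\log\frac{\lambda_1(\gamma)\cdots\lambda_a(\gamma)}{\lambda_{d-a+1}(\gamma)\cdots\lambda_d(\gamma)}
=\sum_{b=1}^{d-1}b(d-b)\,\ell_b(\gamma).
\end{align*}
The form $i$ is continuous, and the weighted closed geodesics are dense in the space of geodesic currents \cite{Bonahon88}. The current of a closed geodesic contains both of its orientations. Therefore
\begin{align*}
2\,i(\omega,\omega)=\sum_{b=1}^{d-1}b(d-b)\int f_b\,dm_\omega.
\end{align*}
By (i), the variational principle, and Theorem~\ref{thm:entropy}, we have $\int f_b\,dm_\omega\geq h(\omega)=NV$. Since $\sum_bb(d-b)=N$, the inequality follows.

If the equality holds, then $m_\omega/|m_\omega|$ is the equilibrium state of every $-f_b$. H\"older functions with the same equilibrium state and the same pressure have the same periods \cite{PP90}. So $\ell_1=\dots=\ell_{d-1}$, and the growth rate in (ii) is $1/(d-1)$. Hence $\rho$ is Fuchsian. The converse follows from Section~\ref{subsec:Fuchs}.
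\end{proof}

\section{Examples: Fuchsian and convex projective structures}

\subsection{Fuchsian representations}
\label{subsec:Fuchs}
Let $\rho$ be Fuchsian, and give the surface the corresponding hyperbolic metric. We identify $\bbR^d$ with the dual of the space of binary forms of degree $d-1$. Then $W_D$ is the annihilator of the forms that vanish on $D$. If $D$ has degree $d-2$, these forms are the products of one fixed form with the linear forms. So $\pi_D$ is a projective map, and $u_D=[x_1,x_2,x_3,x_4]$ for every $D$. Thus
\begin{align*}
\calL(\eta)=N\,L(\cosh^{-2}(l_\eta/2)),\qquad\omega=N\omega_0.
\end{align*}
In this case Theorem~\ref{thm:DI} is $N$ times Bridgeman's identity \eqref{eq:B}, and Theorem~\ref{thm:entropy} says that the normalized Liouville measure has entropy one.

\subsection{Convex projective structures}
Let $d=3$, so that $N=4$. Then $\xi^1(\bbS)$ is a strictly convex curve in the projective plane, and $\xi^2(x)$ is its tangent line at $\xi^1(x)$. An orthogeodesic $\eta$ determines a quadrilateral inscribed in this curve. Four lines pass through its $j$th vertex: two sides, one diagonal, and the tangent line. The number $u_j(\eta):=u_{x_j}$ is their cross ratio. Theorem~\ref{thm:DI} reads
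\begin{align*}
\sum_\eta\bigl(L(u_1(\eta))+L(u_2(\eta))+L(u_3(\eta))+L(u_4(\eta))\bigr)=2\pi^2|\chi(S)|.
\end{align*}

Once the quadrilateral is fixed, $u_j$ depends only on the tangent line at the $j$th vertex. So the four numbers $u_j$ are independent parameters of a configuration of four flags. The cross ratios in \eqref{eq:omega} record only the two products
\begin{align*}
e^{-\omega_1(Q)}=(1-u_3)(1-u_4),\qquad e^{-\omega_2(Q)}=(1-u_1)(1-u_2).
\end{align*}
Thus $\calL$ is not a function of the cross ratios used in \cite{LM09,VY17}.

For a closed surface, the flip exchanges $\omega_1$ and $\omega_2$, so they have the same entropy. Since the entropy is additive in the measure, Theorem~\ref{thm:entropy} gives
\begin{align*}
h(\omega_1)=4\pi^2|\chi(\Sigma)|
\end{align*}
for the Liouville current of every convex projective structure on $\Sigma$.

\end{document}
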